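\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\mst}{\mathrm{MST}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\sz}{\mathrm{sz}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}

\title{Optimal Bounds for Approximating TSP in Doubling Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n$ points in $\mathbb{R}^d$ with $2\le d=O(1)$, a $(1+\eps)$-approximate traveling salesman tour can be computed in time $2^{O(\eps^{-d+1})}\,n\log n$, and the dependence on $\eps$ is optimal under Gap-ETH. Approximation schemes also exist for {\em doubling metrics}, but their exponent of $1/\eps$ is larger, and the right exponent has been unknown. Recent lower bounds show that spanners and tree covers cost an extra factor of $1/\eps$ in doubling metrics, which suggests a similar penalty for TSP.

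We show that there is no penalty. Consider metrics in which a ball of radius $R$ contains $O((R/r)^d)$ points at pairwise distance more than $r$. These include all metrics of doubling dimension $d$ and all subsets of $d$-dimensional normed spaces. For every constant $d>1$, integral or not, we give:
\begin{enumerate}
\item A deterministic $(1+\eps)$-approximation algorithm for TSP with running time $2^{O(\eps^{-d+1})}\,n\log^{O(1)}n$.
\item A matching lower bound: under Gap-ETH, time $2^{o(\eps^{-d+1})}\,n^{O(1)}$ does not suffice.
\end{enumerate}
\end{abstract}

\section{Introduction}

\subsection{Low-Dimensional Euclidean Spaces}

The traveling salesman problem (TSP) asks for a shortest closed tour through $n$ points of a metric space. Arora~\cite{Aro98} gave a polynomial-time approximation scheme for $\mathbb{R}^d$ with $d=O(1)$, and Mitchell~\cite{Mit99} independently gave one for the plane. Rao and Smith~\cite{RS98} combined Arora's method with light $(1+\eps)$-spanners and reached time $(1/\eps)^{O(\eps^{-d+1})}\,n\log n$. Their scheme is one of the main applications of light spanners.

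Kisfaludi-Bak, Nederlof and W\k{e}grzycki~\cite{KNW21} settled the dependence on $\eps$. They gave a randomized algorithm with running time $2^{O(\eps^{-d+1})}\,n\log n$, and ruled out time $2^{o(\eps^{-d+1})}\,n^{O(1)}$ under the Gap Exponential Time Hypothesis (Gap-ETH). These near-linear algorithms cut space along hyperplanes and simplify the tour inside each hyperplane. The exponent $d-1$ is the dimension of the cut.

\subsection{Doubling Metrics}

A metric has {\em doubling dimension} at most $d$ if each ball can be covered by $2^d$ balls of half its radius. As usual, we need only the following consequence.

\begin{definition}[Packing bound]\label{def:packing}
A metric satisfies the {\em $(d,\kappa)$-packing bound} if, for all $0<r\le R$, a ball of radius $R$ contains at most $\kappa(R/r)^d$ points whose pairwise distances exceed $r$.
\end{definition}

Doubling dimension $d$ implies this bound with $\kappa=4^d$, and subsets of a $d$-dimensional normed space satisfy it with $\kappa=3^d$. It therefore lets us compare Euclidean and doubling metrics at the same value of $d$.

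Talwar~\cite{Tal04} gave a quasi-polynomial approximation scheme for TSP in doubling metrics, and Bartal, Gottlieb and Krauthgamer~\cite{BGK16} gave the first polynomial one. Faster schemes are due to Chan and Jiang~\cite{CJ18}, to Gottlieb~\cite{Got15}, who used light spanners to obtain near-linear time, and to Banerjee, Bartal, Gottlieb and Hovav~\cite{BBGH24}. To our knowledge, the best bounds for fixed $d$ have the form $2^{\eps^{-c}}\,n\log^{O(1)}n$, where $c$ is at best an unspecified multiple of $d$.

There is a reason to expect $c\ge d$. La, Le, Solomon, Than, Vinayak, Yang and Zhang~\cite{LLS25} proved that $(1+\eps)$-spanners in doubling dimension $d$ can require $\Omega(n\eps^{-d})$ edges and lightness $\tilde\Omega(\eps^{-d-1})$. Both bounds exceed the Euclidean ones by a factor of $1/\eps$. On their instance, every $(1+\eps)$-spanner contains a clique on $\eps^{-d}$ vertices, so it has treewidth $\Omega(\eps^{-d})$. Their result leaves open whether this loss extends to the problem that light spanners are used to solve.

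\begin{question}\label{q:main}
Can TSP in doubling metrics be approximated within a factor of $1+\eps$ in time $2^{O(\eps^{-d+1})}\,n^{O(1)}$?
\end{question}

\subsection{Our contribution}

We answer Question~\ref{q:main} affirmatively, with an algorithm that is {\bf deterministic and near-linear in $n$}. Throughout, $d$ and $\kappa$ are fixed, and all hidden constants may depend on them. A distance query or an arithmetic operation takes unit time.

\begin{restatable}{theorem}{MainUpper}\label{thm:upper}
Fix $d>1$ and $\kappa\ge1$. Given $\eps\in(0,1)$ and an $n$-point metric satisfying the $(d,\kappa)$-packing bound, one can deterministically compute a $(1+\eps)$-approximate TSP tour in time $2^{O(\eps^{-d+1})}\,n\log^{O(1)}n$.
\end{restatable}

In particular, the theorem holds for doubling dimension $d$ and for every norm on $\mathbb{R}^d$. For integer $d\ge2$, its dependence on $\eps$ is optimal by~\cite{KNW21}. We show that it is {\bf optimal for every $d>1$}.

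\begin{restatable}{theorem}{MainLower}\label{thm:lower}
For every $d>1$ there is a constant $\kappa$ with the following property. Unless Gap-ETH fails, no algorithm computes $(1+\eps)$-approximate TSP tours in time $2^{o(\eps^{-d+1})}\,n^{O(1)}$ for all $n$-point metrics satisfying the $(d,\kappa)$-packing bound.
\end{restatable}

Optimality here refers to the exponent $d$ of the packing bound. As with $\mathbb{R}^d$ itself, the doubling constant of the hard instances may be larger than $2^d$.

\subsection{Technical Overview}

We cut the metric along spheres. For a typical radius in $[2R,3R]$, only $O(\eps^{-d+1})$ points of an $\eps R$-net are close to the sphere, so they can serve as portals. Three obstacles stand between this observation and Theorem~\ref{thm:upper}.

The first is the cost of simplifying the tour near a sphere. Losing an $\eps$ fraction of the length at each of $\log n$ scales is too expensive. In Phase~1, each sphere chooses a resolution according to the local density of the nets, and we contract the net-tree edges near it below that resolution. Adapting the resolution to the density is inspired by the sparsity-sensitive patching of~\cite{KNW21}, and reducing width by contracting a cheap set of edges follows Klein~\cite{Kle08}. Our main new step is the cost analysis, which needs no hyperplanes. We view the minimum spanning tree as a continuum and consider its one-dimensional Hausdorff content at each scale. This quantity is monotone in the scale, and a dense ball forces it to drop. The cost of all contractions telescopes to $O(\eps)\cdot\mst$.

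The second obstacle is the set of long edges, which is the source of the spanner lower bound of~\cite{LLS25}. An optimal tour has only $O(1)$ edges of each length scale at each location, a property also exploited by the exact Euclidean algorithm of de Berg, Bodlaender, Kisfaludi-Bak and Kolay~\cite{BBKK23}. In Phase~2 we provide $O(1)$ {\em slots} for these edges, each storing the two endpoints to a limited precision. An edge of length $2^m\eps R$ near a sphere of scale $R$ gets only $O(m+1)$ bits. All the slots near a sphere then hold $O(\eps^{-d+1})$ bits, even though they can describe far more than $\eps^{-d+1}$ candidate edges.

The third obstacle is that a cluster of a hierarchical partition can be bounded by spheres of many scales. We use no such partition. Our construction makes every sphere a small separator of one auxiliary graph. In Phase~3 we apply these separators in an order that keeps all boundaries small, and run a dynamic program using the rank-based method of~\cite{BCKN15}.

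\section{Preliminaries}\label{sec:prel}

Let $(X,\delta)$ be the input metric and let $B(x,r)$ denote a closed ball. We write $\opt$ and $\mst$ for the lengths of an optimal tour and of a minimum spanning tree, so $\mst\le\opt$. The total length of a multiset $F$ of edges is $\delta(F)$. Logarithms are to base~$2$, and $x^+=\max\{x,0\}$. It suffices to find a $(1+O(\eps))$-approximation when $\eps=2^{-s}$ for an integer $s\ge1$. We put
\[
q=\eps^{-d+1}.
\]
Since $d>1$, we have $s^2=O(q)$ and $\eps^{-O(1)}\le 2^{O(q)}$.

\paragraph{Nets.}
An {\em $r$-net} is a subset whose pairwise distances exceed $r$ and which has a point within distance $r$ of every point of $X$. By the packing bound, a ball of radius $R\ge r$ can be covered by $O((R/r)^d)$ balls of radius $r$.

Let $D$ be the largest distance from some fixed point, so $\opt\ge2D$. We replace $X$ by an $(\eps D/n)$-net. This does not increase $\opt$, and the removed points can be inserted into any tour at a total cost of $2\eps D\le\eps\cdot\opt$. After scaling, all nonzero distances lie in $(1,2^L]$, where $L=\lceil\log(2n/\eps)\rceil$ and $2^L=O(\mst)$.

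Fix nested sets $X=N_0\supseteq N_1\supseteq\dots\supseteq N_L$, where $N_i$ is a $2^i$-net. The set $N_L$ is a single point. For $i<L$, the {\em parent} of $y\in N_i$ is a point of $N_{i+1}$ within distance $2^{i+1}$, chosen to be $y$ itself if $y\in N_{i+1}$. If the two points differ, they are joined by a {\em tree edge of level $i$}. Each point has $O(1)$ children at each level. Let $x^{(i)}\in N_i$ be the level-$i$ ancestor of $x$. For $i<0$, put $N_i=X$ and $x^{(i)}=x$. The tree path from $x$ to $x^{(i)}$ has length less than $2^{i+1}$.

The standard top-down construction (see, e.g.,~\cite{HM06}) performs the initial reduction and builds these nets in $O(nL)$ time. For $\lambda\ge1$, it also lists $N_i\cap B(x,\lambda2^i)$ for all $x$ and $i$ in $O(nL\lambda^d)$ time.

\begin{observation}\label{obs:net}
For $0\le i\le L$, we have $2^i|N_i|=O(\mst)$.
\end{observation}
\begin{proof}
A tour of $N_i$ has length at least $2^i(|N_i|-1)$, and there is one of length at most $2\,\mst$. Also, $2^i\le2^L=O(\mst)$.
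\end{proof}

\begin{lemma}\label{lem:twoopt}
Orient an optimal tour. For every $i$ and $z\in N_i$, it has $O(1)$ edges $(u,v)$ with $u^{(i)}=z$ and $2^{i-1}<\delta(u,v)\le2^i$.
\end{lemma}
\begin{proof}
All the endpoints lie in $B(z,3\cdot2^i)$. Partition this ball into $O(1)$ parts of diameter at most $2^{i-1}$. Suppose that two such edges $(u,v)$ and $(u',v')$ have their tails in one part and their heads in one part. The four endpoints are then distinct. Replacing these edges by $uu'$ and $vv'$ gives a shorter tour, a contradiction.
\end{proof}

Two partitions of a set $W$ are {\em jointly connected} if their finest common coarsening has a single block.

\begin{lemma}[Rank-based reduction~\cite{BCKN15}]\label{lem:rank}
Given a family $\mathcal{A}$ of weighted partitions of a nonempty set $W$, one can compute in time $|\mathcal{A}|\,2^{O(|W|)}$ a subfamily of size at most $2^{|W|}$ with the following property. Whenever a partition $\pi$ is jointly connected with a member of $\mathcal{A}$, it is jointly connected with a member of the subfamily of no larger weight.
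\end{lemma}

The proof of the lemma marked $(\star)$ appears in Appendix~\ref{sec:omitted}.

\section{Lower Bound for Approximating TSP}\label{sec:lower}

\MainLower*

Gap-ETH~\cite{Din16,MR17} asserts that, for some $\gamma>0$, no $2^{o(N)}$-time algorithm distinguishes satisfiable 3-CNF formulas of size $O(N)$ from those in which every assignment violates a $\gamma$ fraction of the clauses. We may assume that each variable occurs $O(1)$ times~\cite{PY91}. Replace each clause $x\vee y\vee z$ by the three constraints $(\neg x,a,b)$, $(b,y,c)$ and $(c,e,\neg z)$, where $a,b,c,e$ are new variables and each constraint requires exactly one true literal. These constraints can all be satisfied if and only if the clause holds.

We thus start from $\Theta(N)$ such constraints, with $O(1)$ occurrences per variable. We must decide whether all of them can be satisfied or every assignment violates $\Omega(N)$. As in the Euclidean reduction of~\cite{KNW21}, we connect small gadgets by long wires. The gadgets use the exclusive-or construction of~\cite{GJT76}.

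\paragraph{The graph.}
A {\em gadget} consists of two terminals joined by internally disjoint paths, called {\em lines}. The interior of a line is a sequence of zero or more {\em blocks}, each with four consecutive vertices. A variable gadget has a line for each of its two literals, with one block per occurrence of that literal. A constraint gadget has a line with one block for each of its three literals.

Place the variable gadgets on the left and the constraint gadgets on the right. Add gadgets consisting of a single edge until both sides have $2^h=\Theta(N)$ gadgets. A {\em wire} is a path of $\ell$ edges with new interior vertices, where $\ell\ge2$ is fixed below. For each occurrence of a literal, let $a_1a_2a_3a_4$ and $b_1b_2b_3b_4$ be its two blocks, and join $a_i$ to $b_i$ by a wire for each $i$. Finally, order the gadgets cyclically, alternating sides, and join the second terminal of each to the first terminal of the next by a wire. Every gadget vertex is now the end of exactly one wire. Call the resulting graph $G$; it has $n=\Theta(N\ell)$ vertices.

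\begin{claim}\label{clm:gap}
If all constraints can be satisfied, then $G$ is Hamiltonian. If every assignment violates $\Omega(N)$ constraints, then every cyclic order of $V(G)$ has $\Omega(N)$ consecutive pairs that are not edges.
\end{claim}
\begin{proof}
Given a satisfying assignment, call the line of the false literal {\em active} in each variable gadget, and the line of the true literal active in each constraint gadget. Exactly one block of each occurrence is on an active line. Visit the gadgets in their cyclic order, crossing each along its active line or its single edge. Traverse an active block $a_1a_2a_3a_4$ in the order $a_1b_1b_2a_2a_3b_3b_4a_4$, using the four wires. This is a Hamiltonian cycle.

Now consider any cyclic order. Call a gadget {\em clean} if no consecutive non-edge has an endpoint in the gadget or on one of its wires. Each non-edge spoils at most four gadgets. The order uses all wires of a clean gadget, so its edges inside that gadget form a perfect matching. Such a matching selects exactly one active line, whose first and last edges it contains. It contains $a_2a_3$ in each block of that line, and contains $a_1a_2$ and $a_3a_4$ in every other block.

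Suppose that both gadgets of an occurrence are clean. If its two blocks were both active, or both inactive, then two wires and two matching edges would close a cycle that misses some vertices. Hence exactly one block is active. Set a literal to false when its line in a clean variable gadget is active, and set the other variables arbitrarily. This satisfies each constraint whose gadget and three variable gadgets are clean. Each non-edge therefore accounts for $O(1)$ violated constraints.
\end{proof}

\paragraph{The metric.}
Give the gadgets on each side distinct addresses in $\{0,1\}^h$. The wires form a bipartite multigraph of bounded degree on the gadgets, so they split into $O(1)$ matchings. By the rearrangeability of the Bene\v{s} network~\cite{Ben65}, each permutation of $\{0,1\}^h$ is a product of $2h-1$ permutations that may change only bit $0,1,\dots,h-1,\dots,1,0$, respectively. Route each matching through these $2h-1$ {\em stages}. At the start of a stage, each address holds $O(1)$ wires.

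Put $\ell_j=\lceil2^{j/(d-1)}\rceil$, and represent an address $\sigma$ by the vector $(\ell_j\sigma_j)_{j<h}$. A stage for bit $j$ lasts $\ell_j$ time steps. During it, a wire either stays in place or moves at unit speed to the address with bit $j$ flipped. Let $\ell$ be the total duration, so $\ell=O(N^{1/(d-1)})$. Map the $t$-th vertex $x$ of a wire to $p(x)=(t,\text{position of the wire at time }t)$. Adjacent vertices have images at $\ell_\infty$ distance at most~$1$. Define the metric
\[
\delta(x,y)=\max\bigl\{\min\{d_G(x,y),2\},\ \|p(x)-p(y)\|_\infty\bigr\}.
\]
Adjacent vertices are at distance $1$, and all other distinct pairs are at distance at least $2$.

\begin{claim}\label{clm:dim}
This metric satisfies the $(d,\kappa)$-packing bound for a constant $\kappa$ independent of $N$.
\end{claim}
\begin{proof}
Let $1\le r\le R$. Fix a time in a stage for bit $j_0$, and consider the wires whose positions lie in an $\ell_\infty$ ball of radius $2R$. Their addresses agree on all bits $j\ne j_0$ with $\ell_j>4R$. Classify them by the initial value of bit $j_0$, by whether they flip it, and by the bits with $r<\ell_j\le4R$. There are $O((R/r)^{d-1})$ classes, each of diameter at most $r$. For $r=1$, each class contains $O(1)$ wires.

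A $\delta$-ball of radius $R\ge1$ spans $O(R)$ time steps, so it has $O(R^d)$ vertices. This proves the packing bound for $r<8$, since balls of radius less than $1$ are singletons. For $r\ge8$, split the time range into $O(R/r)$ intervals of length $r/4$. At the start of each interval, classify the relevant wires as above with $r/2$ in place of $r$. This partitions the ball into $O((R/r)^d)$ sets of $\delta$-diameter at most $r$.
\end{proof}

By Claim~\ref{clm:gap}, either $\opt=n$ or $\opt\ge n+\Omega(N)$. A $(1+\eps)$-approximation distinguishes these cases for some $\eps=\Theta(1/\ell)$. Since $\eps^{-d+1}=O(N)$ and $n=N^{O(1)}$, Theorem~\ref{thm:lower} follows.

\section{A Near-Linear Time Approximation Scheme}\label{sec:upper}

\MainUpper*

We use the notation of Section~\ref{sec:prel}, and put
\[
J=\lceil\log L\rceil,\qquad Q=q+J,\qquad \tau=L/\eps.
\]
The algorithm runs $\tau$ {\em trials} and returns the shortest tour found. Phase~1 chooses the spheres for all trials. Phases~2 and~3 are run once per trial.

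\subsection{Phase 1: Choosing the Spheres}

There is one {\em sphere} $b=(k,c)$ for each level $1\le k\le L$ and center $c\in N_k$. Its scale is $R=R_b=2^k$, and it will receive a radius $\rho\in[2R,3R]$. A point is {\em inside} $b$ if it belongs to $B(c,\rho)$, and {\em outside} otherwise. For $0\le i\le k$, define the {\em shell} and the {\em density}
\[
S_b(i)=\{y\in N_i:\ |\delta(c,y)-\rho|<16\cdot2^i\},\qquad
\theta_b(i)=2^{i-k}\,|N_i\cap B(c,19R)|.
\]
For $i<0$, put $\theta_b(i)=0$. The density does not depend on $\rho$. In this subsection, $\mathbb{E}$ denotes the average over $\rho\in[2R,3R]$.

\begin{observation}\label{obs:shell}
The shells have the following properties.
\begin{enumerate}
\item For $i<k$, parents of points in $S_b(i)$ lie in $S_b(i+1)$. Hence $|S_b(i)|=O(|S_b(i+1)|)$.
\item Every point of $N_k$ inside $b$ belongs to $S_b(k)$.
\item $\mathbb{E}|S_b(i)|\le32\,\theta_b(i)=O(2^{(k-i)(d-1)})$.
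\end{enumerate}
\end{observation}
\begin{proof}
The first two items follow from the triangle inequality. For the third, shell points lie in $B(c,19R)$, and each belongs to the shell for an interval of radii of length at most $32\cdot2^i$. The last estimate is the packing bound.
\end{proof}

For an integer $j\ge0$, the level $k-s-j$ corresponds to the resolution $2^{-j}\eps R$. We call $b$ {\em $j$-dense} if
\[
\theta_b(k-s-j)\ \ge\ t_j:=2^{-j}q+C_0,
\]
where $C_0$ is a large constant. Let $j_b$ be the least $j\le J$ for which $b$ is $j$-dense, or $J$ if there is none. The {\em floor} of $b$ is the level $f_b=k-s-j_b$.

We will contract the tree edges that leave the shells below the floor, and keep the remaining shells in the states of a dynamic program. The corresponding costs are measured by
\[
\Pi_b=\sum_{0\le i<f_b}2^{i+1}|S_b(i)|,\qquad
\Psi_b=\sum_{\max\{0,f_b+1\}\le i\le k}\bigl(1+(i-k+s)^+\bigr)\,|S_b(i)|.
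\]

\begin{lemma}\label{lem:budget}
Every sphere has $\mathbb{E}\,\Psi_b=O(Q)$. Moreover, $\sum_b\mathbb{E}\,\Pi_b=O(\eps)\cdot\mst$.
\end{lemma}

The second assertion is the heart of the analysis. To prove it, embed $X$ isometrically in $\ell_\infty^n$, and let $\mathcal{T}$ be the union of the segments corresponding to the edges of a minimum spanning tree. For $r>0$, let $\cH(r)$ be the infimum of $\sum_{E}\mathrm{diam}(E)$ over all finite covers of $\mathcal{T}$ by sets $E$ of diameter at most $r$. This is the Hausdorff content at scale $r$. It is nonincreasing in $r$, and $0\le\cH(r)\le\mst$. The algorithm never computes it.

\begin{claim}\label{clm:content}
Let $r=2^i$ with $0\le i\le L$. If $Y\subseteq N_i$ is covered by $m$ balls of radius $r'\ge r$, then
\[
r|Y|=O\bigl(\cH(r)-\cH(5r')+mr'\bigr).
\]
\end{claim}
\begin{proof}
We may assume $|Y|\ge2$. All balls in this proof are taken in $\ell_\infty^n$. Consider a cover of $\mathcal{T}$ by sets of diameter at most $r$, and let $y\in Y$. Since $\mathcal{T}$ is connected and contains another point of $Y$, the distance from $y$ takes every value in $[0,r/2]$ on $\mathcal{T}$. Thus the sets meeting $B(y,r/2)$ have total diameter at least $r/2$.

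If one set meets several of these balls, their centers are within distance $2r$ of each other. By the packing bound in $X$, there are $O(1)$ such centers. Therefore, the sets meeting at least one of the balls have total diameter $\Omega(r|Y|)$.

Remove these sets, and add the $m$ given balls with their radii enlarged to $5r'/2$. The enlarged balls contain every removed set. We obtain a cover by sets of diameter at most $5r'$, whose total diameter has changed by at most $5mr'-\Omega(r|Y|)$. Taking the infimum over the original cover proves the claim.
\end{proof}

\begin{claim}\label{clm:dense}
If $C_0$ is large enough, then for every $j\ge0$,
\[
\sum_{b=(k,c)\text{ is $j$-dense}}R_b\,\theta_b(k-s-j)=O(j+1)\cdot\mst.
\]
\end{claim}
\begin{proof}
Fix a level $k$ with $i=k-s-j\ge0$, and write $R=2^k$ and $r=2^i$. Let $\nu$ be the number of $j$-dense spheres of level $k$, and let $\Sigma_k$ be their contribution to the sum. By definition, $\Sigma_k\ge\nu Rt_j$.

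Let $Y$ consist of the points of $N_i$ within distance $19R$ of the centers of these spheres. Each point is counted for $O(1)$ centers, so $\Sigma_k=O(r|Y|)$. For a large constant $\Gamma\ge1$, put
\[
r'=\min\bigl\{R,\ \Gamma\,2^{j/(d-1)}\eps R\bigr\}\ \ge\ r.
\]
We can cover $Y$ by $m=O(\nu(R/r')^d)$ balls of radius $r'$, and
\[
mr'=O\bigl(\nu R\,(R/r')^{d-1}\bigr)=O\Bigl(\nu R\Bigl(1+\frac{2^{-j}q}{\Gamma^{d-1}}\Bigr)\Bigr).
\]
The hidden constants do not depend on $\Gamma$ or $C_0$. For large enough $\Gamma$ and $C_0$, the term $mr'$ in Claim~\ref{clm:content} therefore contributes at most $\nu Rt_j/2\le\Sigma_k/2$ to the resulting bound on $\Sigma_k$. Hence $\Sigma_k=O(\cH(r)-\cH(5r'))$.

There is an integer $u=O(j+1)$, independent of $k$, with $5r'\le2^ur$. Summing over $k$ gives
\[
\sum_k\Sigma_k=O\Bigl(\sum_{i\ge0}\bigl(\cH(2^i)-\cH(2^{i+u})\bigr)\Bigr)=O(u)\cdot\mst.\qedhere
\]
\end{proof}

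\begin{proof}[Proof of Lemma~\ref{lem:budget}]
We use item~3 of Observation~\ref{obs:shell}. The sphere $b$ is not $j$-dense for any $j<j_b$. Thus the levels $f_b<i\le k-s$ contribute $O(\sum_{j<J}t_j)=O(Q)$ to $\mathbb{E}\,\Psi_b$. A level $i=k-s+m$ with $1\le m\le s$ contributes $O((1+m)2^{-m(d-1)}q)$. These terms sum to $O(q)$, since $d>1$.

For the second assertion, abbreviate $\vartheta_b(j)=\theta_b(k-s-j)$. Then
\[
\mathbb{E}\,\Pi_b=O(\eps)\sum_{j>j_b}2^{-j}R_b\,\vartheta_b(j).
\]
For fixed $j$ and $k$, Observation~\ref{obs:net} and the packing bound give $\sum_{c\in N_k}R_b\,\vartheta_b(j)=O(\mst)$. The terms with $j\ge J$ therefore contribute $O(\eps\,2^{-J}L)\cdot\mst=O(\eps)\cdot\mst$ in total.

Now suppose $j_b<j<J$, so that $b$ is $j_b$-dense. Either $b$ is also $j$-dense, or $\vartheta_b(j)<t_j\le t_{j_b}\le\vartheta_b(j_b)$. Consequently,
\[
\sum_{j_b<j<J}2^{-j}\vartheta_b(j)\ \le \sum_{j:\ b\text{ is $j$-dense}}2^{-j}\vartheta_b(j),
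\]
where the terms of the second kind are charged to the term $j=j_b$ on the right. By Claim~\ref{clm:dense}, these terms contribute $O(\eps)\sum_{j\ge0}2^{-j}(j+1)\cdot\mst=O(\eps)\cdot\mst$.
\end{proof}

\paragraph{The radii.}
Call a radius {\em good} for $b$ if $\Psi_b\le4\,\mathbb{E}\,\Psi_b$ and $\Pi_b\le4\,\mathbb{E}\,\Pi_b$. By Markov's inequality, the good radii have measure at least $R/2$. They form a closed set, because shells are defined by strict inequalities. A greedy scan therefore finds $\tau$ good radii with pairwise gaps at least $R/(2\tau)$. In trial number $t$, every sphere uses its $t$-th radius.

In each trial, let $P$ be the set of tree edges joining a point of $S_b(i)$ to its parent, over all spheres $b$ and all $0\le i<f_b$. Lemma~\ref{lem:budget} shows that, in every trial,
\begin{equation}\label{eq:phase1}
\delta(P)=O(\eps)\cdot\mst\qquad\text{and}\qquad\Psi_b=O(Q)\ \text{ for all }b.
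\end{equation}
We call the connected components of the forest $(X,P)$ {\em classes}.

\subsection{Phase 2: Rounding the Tour}

Fix a trial. There is one {\em group} $g=(i,z)$ for each level $0\le i\le L$ and center $z\in N_i$. A sphere $(k,c)$ of radius $\rho$ {\em touches} $g$ if $|\delta(c,z)-\rho|<6\cdot2^i$. Define the {\em precision} and the {\em point set} of $g$ by
\[
m(g)=\min\Bigl(\{s\}\cup\{(i-k+s)^+:\text{ a sphere of level $k$ touches }g\}\Bigr),
\]
\[
V(g)=N_{i-2m(g)}\cap B(z,5\cdot2^i).
\]
Thus large spheres reduce the precision of the groups they touch. By the packing bound, $|V(g)|=2^{O(1+m(g))}$.

\begin{claim}\label{clm:precision}
For every group $g$, the average of $4^{-m(g)}$ over the trials is $O(\eps)$.
\end{claim}
\begin{proof}
Let $g=(i,z)$. At each level $k>i$, only spheres with centers in $B(z,6\cdot2^k)$ can touch $g$, and there are $O(1)$ of them. Each touches $g$ for an interval of radii of length $12\cdot2^i$. By the spacing of the chosen radii, this happens in at most a $1/\tau+24\cdot2^{i-k}$ fraction of the trials.

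For $0\le m<s$, the event $m(g)\le m$ requires a touching sphere of level at least $i+s-m$. Its frequency is therefore $O(L/\tau+2^{m-s})=O(2^m\eps)$. The required average is at most $4^{-s}+\sum_{m<s}4^{-m}\,O(2^m\eps)=O(\eps)$.
\end{proof}

\paragraph{The contracted instance.}
Each group $g$ has $C_1$ {\em slots}, where $C_1$ is one more than the bound in Lemma~\ref{lem:twoopt}. A {\em labeling} either leaves a slot empty or assigns it a label $(y,y',t)$, with distinct $y,y'\in V(g)$ and $t\in\{1,2\}$. This label represents $t$ copies of the edge $yy'$ and costs $t\,\delta(y,y')$. A labeling is {\em feasible} if its edges form a connected multigraph on the set of all classes, with all degrees even. An edge within a class counts as a loop.

\begin{lemma}\label{lem:round}
In every trial, a feasible labeling of cost $w$ can be converted into a tour of length at most $w+O(\eps)\cdot\opt$. In some trial, there is a feasible labeling of cost at most $(1+O(\eps))\cdot\opt$.
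\end{lemma}
\begin{proof}
Add $P$ to the edges of a feasible labeling. The resulting multigraph on $X$ is connected, and each class has an even number of odd-degree vertices. Since $P$ forms a spanning tree of each class, duplicating a subset of $P$ makes all degrees even. Shortcutting an Euler tour gives a tour of length at most $w+2\delta(P)$. Now apply~\eqref{eq:phase1}.

For the second assertion, fix an oriented optimal tour. Consider its edge $(u,v)$, with $2^{i-1}<\delta(u,v)\le2^i$. Put $g=(i,u^{(i)})$ and $a=i-2m(g)$. Replace the edge by the tree path from $u$ to $u^{(a)}$, the edge $u^{(a)}v^{(a)}$ if these points differ, and the tree path from $v^{(a)}$ to $v$. The length increases by at most
\[
4\cdot2^{a+1}\le16\cdot4^{-m(g)}\,\delta(u,v).
\]
The group $g$ does not depend on the trial. By Claim~\ref{clm:precision}, in some trial the resulting closed walk has length at most $(1+O(\eps))\cdot\opt$.

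Both $u^{(a)}$ and $v^{(a)}$ lie in $N_a$, within distance $2^{i+1}+2^i+2^{i+1}=5\cdot2^i$ of $u^{(i)}$. They therefore belong to $V(g)$, and we assign the edge between them to $g$. We assign the level-$i$ tree edge from $y$ to its parent to the group $(i,y)$, whose point set contains both endpoints. By Lemma~\ref{lem:twoopt}, each group receives at most $C_1$ distinct edges. Removing parallel copies in pairs reduces each multiplicity within a group to $1$ or $2$, preserving connectivity and parity. This gives the required labeling.
\end{proof}

\subsection{Phase 3: Solving the Contracted Instance}

Let $\cG$ be the bipartite graph whose {\em nodes} are the classes and the slots. A slot of $g$ is adjacent to every class meeting $V(g)$. There are $O(nL)$ nodes. A class has {\em size} $1$, and a slot of $g$ has size $1+m(g)$, so the number of labels of a slot is at most exponential in its size. Write $\sz(Y)$ for the total size of a set $Y$ of nodes.

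Every node also has a level and a location. A class has level $0$ and is located at an arbitrary one of its points. A slot of $(i,z)$ has level $i$ and location $z$.

For a sphere $b=(k,c)$, call a class a {\em portal} if it meets one of the shells $S_b(i)$, $0\le i\le k$. Partition the nodes as follows:
\begin{itemize}
\item $Z_b$ contains the portals, and the slots of all groups $(i,z)$ touched by $b$ with $k-s<i\le k+2s$.
\item $\In_b$ contains the remaining nodes that have level at most $k$ and are located inside $b$.
\item $\Out_b$ contains all other nodes.
\end{itemize}

\begin{lemma}\label{lem:sep}
For every sphere $b$, we have $\sz(Z_b)=O(Q)$, and $\cG$ has no edge between $\In_b$ and $\Out_b$.
\end{lemma}
\begin{proof}
Suppose first that $f_b\ge0$. By Observation~\ref{obs:shell} and the definition of $P$, every point of a shell below the floor is in the same class as its ancestor in $S_b(f_b)$. Also, $|S_b(f_b)|=O(|S_b(f_b+1)|)$. Hence there are $O(\Psi_b)$ portals. If $f_b<0$, this bound is immediate.

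A touched group $(i,z)$ with $k-s<i\le k$ has $z\in S_b(i)$ and precision at most $i-k+s$. The slots of these groups have total size $O(\Psi_b)$. At each level $k<i\le k+2s$, the sphere touches $O(1)$ groups, since their centers lie in $B(c,8\cdot2^i)$. Their slots have total size $O(s^2)=O(q)$. Thus~\eqref{eq:phase1} gives $\sz(Z_b)=O(Q)$.

Next, we show that a class with points both inside and outside $b$ is a portal. Such a class contains a tree edge crossing $b$, say of level $i$. If $i\le k$, its lower endpoint belongs to $S_b(i)$. If $i>k$, its inside endpoint belongs to $N_k$, and hence to $S_b(k)$. Therefore, a class that is not a portal is in $\In_b$ when its points are inside, and in $\Out_b$ when they are outside.

Finally, consider a slot of $g=(i,z)$ that is not in $Z_b$, and a point $y\in V(g)$ whose class is not a portal. We check that the slot and the class are on the same side.
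\begin{itemize}
\item Suppose that $b$ does not touch $g$. Then $y$ and $z$ are both inside or both outside. If they are inside, then $i\le k$, since $b$ touches every group of level at least $k$ whose center is inside it. In either case the two nodes are on the same side.
\item Suppose that $b$ touches $g$ and $i\le k-s$. Then $m(g)=0$, so $y\in N_i$ and $|\delta(c,y)-\rho|<11\cdot2^i$. Thus $y\in S_b(i)$, contrary to its choice.
\item Suppose that $b$ touches $g$ and $i>k+2s$. The slot is in $\Out_b$. Moreover, $y\in N_{i-2s}\subseteq N_k$. Since $y\notin S_b(k)$, it is outside $b$, and its class is in $\Out_b$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:balance}
There are a constant $K\ge2$ and a number $a=O(s)$ with the following property. For every set $Y$ of nodes with $\sz(Y)>Ka$, some sphere $b$ satisfies
\[
\max\{\sz(Y\cap\In_b),\ \sz(Y\cap\Out_b)\}\le(1-1/K)\,\sz(Y).
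\]
Such a sphere can be found in time $|Y|\,L^{O(1)}$.
\end{lemma}
\begin{proof}
For $c\in N_k$, the {\em cell} $(k,c)$ consists of the nodes of level at most $k$ whose location has level-$k$ ancestor $c$. A cell of level $0$ contains at most one class and $C_1$ slots, so its size is at most $a:=1+C_1(1+s)$. The cell of level $L$ contains all nodes.

Choose a cell $(k,c)$ of least level that contains at least a $1/K$ fraction of $\sz(Y)$. We find it by summing sizes over the ancestors of the nodes of $Y$. Since $\sz(Y)>Ka$, we have $k\ge1$. Let $b$ be the sphere $(k,c)$. All nodes of the cell are located within distance $2^{k+1}\le\rho$ of $c$, so none is in $\Out_b$. This proves the bound for $\Out_b$.

Every level-$k$ slot located inside $b$ belongs to $Z_b$. The nodes of $\In_b$ therefore lie in cells of level $k-1$ with centers in $B(c,4\cdot2^k)$. There are at most $K/2$ such cells if $K$ is large enough. Each contains less than a $1/K$ fraction of $\sz(Y)$, so $\sz(Y\cap\In_b)\le\sz(Y)/2$.
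\end{proof}

These separators suffice to solve the contracted instance exactly.

\begin{restatable}{lemma}{DPLemma}\label{lem:dp}
$(\star)$ In each trial, one can find a cheapest feasible labeling, if one exists, in time $2^{O(Q)}\,nL^{O(1)}$.
\end{restatable}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
In each trial, we apply Lemma~\ref{lem:dp} and convert its labeling into a tour. By Lemma~\ref{lem:round}, the shortest of these tours has length at most $(1+O(\eps))\cdot\opt$.

It remains to bound the running time. We compute the neighbor lists of Section~\ref{sec:prel} with $\lambda=20\eps^{-2}$. At each level, a point lies in $O(1)$ of the balls $B(c,19\cdot2^k)$. The densities can thus be computed in time $O(nL^2)$, and the step functions $\Psi_b$ and $\Pi_b$ have $O(nL^2)$ breakpoints in total. Sorting the breakpoints gives the good radii. In each trial, the same lists give $P$, the precisions, the point sets of the groups, and all sets $Z_b$, in time $n(L/\eps)^{O(1)}$.

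There are $\tau=L/\eps$ trials, and $2^{O(Q)}=2^{O(q)}L^{O(1)}$. Since $L=O(\log n+s)$, the total time is $2^{O(q)}\,n\log^{O(1)}n$. Dividing $\eps$ by a constant gives the stated approximation ratio.
\end{proof}

\appendix
\section{Omitted Proofs}\label{sec:omitted}

\DPLemma*

\begin{proof}
We first build a recursion tree, and then fill in a table for each of its calls.

\paragraph{The recursion.}
A call is a pair $(U,W)$ of disjoint node sets such that every neighbor of $U$ in $\cG$ lies in $U\cup W$. At the root, $W$ consists of one fixed class $x_0$, and $U$ contains all other nodes. A call with $\sz(U)\le Ka$ is a leaf. Otherwise, let $Y=W$ if the depth is odd and $\sz(W)>Ka$, and let $Y=U$ in all other cases. Apply Lemma~\ref{lem:balance} to $Y$ to obtain a sphere $b$. With $Z=Z_b\cap(U\cup W)$, the two children are
\[
(U_1,W_1)=\bigl(U\cap\In_b,\ (W\cap\In_b)\cup Z\bigr),\qquad
(U_2,W_2)=\bigl(U\cap\Out_b,\ (W\cap\Out_b)\cup Z\bigr).
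\]
They are valid calls by Lemma~\ref{lem:sep}.

Let $\zeta=O(Q)$ bound all sizes $\sz(Z_b)$. A step from even depth increases $\sz(W)$ by at most $\zeta$. After a step from odd depth, the new size is at most $\max\{Ka,(1-1/K)\sz(W)\}+\zeta$. By induction, $\sz(W)\le Ka+2K\zeta$ at every even depth. Hence $\sz(W)=O(Q)$ in all calls.

The size of $U$ shrinks by a factor of $1-1/K$ in every two steps, so the depth is $O(L)$. At each depth, the sets $U$ are disjoint. There are therefore $nL^{O(1)}$ calls, and the recursion is built in time $n(LQ)^{O(1)}$.

\paragraph{The tables.}
Given a labeling, call all classes and all nonempty slots {\em present}. Form a multigraph $F$ on the present nodes by joining a slot labeled $(y,y',t)$ with $t$ edges to the class of $y$ and with $t$ edges to the class of $y'$. All these edges are edges of $\cG$. The labeling is feasible exactly when $F$ is connected and every class has even degree.

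Fix a call $(U,W)$ and a labeling of the slots in $U\cup W$. Let $F_U$ consist of the present nodes of $U\cup W$ and the edges with an endpoint in $U$. The labeling is a {\em partial solution} if every class in $U$ has even degree in $F_U$, and every component of $F_U$ meets $W$. Its cost is the cost of the slots in $U$. Its {\em type} records the labels of the slots in $W$ and the degree parities in $F_U$ of the classes in $W$. There are $2^{O(Q)}$ types. The components of $F_U$ also define a partition of the present nodes of $W$. Since $x_0\notin U$, every feasible labeling restricts to a partial solution.

At a leaf, we generate all partial solutions by trying the $2^{O(Q)}$ labelings. At an internal call, we try every labeling of the slots in $W\cup Z$, together with every pair of entries from the children's tables that agree with it. Each edge of $F_U$ belongs to $F_{U_1}$, belongs to $F_{U_2}$, or has both endpoints in $W\cup Z$, and these cases are disjoint. The children's types and partitions thus determine whether the combination is a partial solution, and also determine its type and partition.

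For each type, we apply Lemma~\ref{lem:rank} to the generated partial solutions, weighted by cost, and store those that remain. If a type has no present node in $W$, it has at most one partial solution, which we keep. Each table has $2^{O(Q)}$ entries, stored with pointers to the children's entries, and takes $2^{O(Q)}$ time to compute.

\paragraph{Correctness.}
We prove the following statement by induction over the calls. Given any feasible labeling, one can change only the slots in $U$, preserving feasibility and not increasing the cost, so that its restriction belongs to the table of $(U,W)$.

At an internal call, apply the statement to the first child and then to the second. The second change does not affect the first restriction, since $U_2$ is disjoint from $U_1\cup W_1$. The restriction to $(U,W)$ is now one of the generated partial solutions. At a leaf, this holds from the start. If $W$ has no present node, we are done.

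Otherwise, let $\pi$ be the partition of the present nodes of $W$ induced by the components of $F-U$. Each of these components meets $W$, because $F$ is connected. Moreover, $\pi$ is jointly connected with the partition of our partial solution. Lemma~\ref{lem:rank} provides a stored partial solution of the same type and no greater cost that is also jointly connected with $\pi$. Substituting it preserves connectivity and all degree parities. This completes the induction.

At the root, every partial solution is connected. The degree of $x_0$ is even as well, because the class degrees have an even sum. Thus every stored entry is feasible, and the cheapest entry is optimal.
\end{proof}

\end{document}
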